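\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.05in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Meas}{Meas}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rec}{rec}
\def\cyc{\mathrm{cyc}}
\def\N{\mathrm{N}}
\def\Z{\mathbf{Z}}\def\Q{\mathbf{Q}}\def\R{\mathbf{R}}\def\A{\mathbf{A}}
\def\T{\mathbf{T}}\def\B{\mathbf{B}}\def\G{\mathbf{G}}
\def\bp{\mathbf{p}}\def\bh{\mathbf{h}}
\def\cO{\mathcal{O}}\def\cT{\mathcal{T}}\def\cS{\mathcal{S}}
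\def\cH{\mathcal{H}}\def\cC{\mathcal{C}}\def\cF{\mathcal{F}}
\def\sO{\mathscr{O}}\def\sG{\mathscr{G}}\def\sM{\mathscr{M}}\def\sI{\mathscr{I}}
\def\fa{\mathfrak{a}}\def\fb{\mathfrak{b}}\def\fc{\mathfrak{c}}
\def\fp{\mathfrak{p}}\def\fq{\mathfrak{q}}\def\fn{\mathfrak{n}}\def\fm{\mathfrak{m}}

\begin{document}
\title{A Proof of the Dasgupta--Spie\ss\ Conjecture\\ on the Gross Regulator Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dasgupta and Spie\ss\ conjectured that the Eisenstein cocycle computes every principal minor of Gross's regulator matrix, and therefore its characteristic polynomial. We prove this for all totally real fields, all totally odd characters and all primes $p$, in the stronger form where the local logarithms are replaced by arbitrary continuous homomorphisms. It follows that Dasgupta's formula for Brumer--Stark units holds up to roots of unity with no condition on $p$. The proof realizes the analytic side as the constant term of a $p$-adic Hilbert modular form, constructed from the coherent cohomology of ordinary abelian schemes.
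\end{abstract}

\tableofcontents

\section{Introduction}

Fix a totally real field $F$ of degree $n$, a prime $p$, and a totally odd character $\chi$ of $\Gal(\overline F/F)$ of finite order, with values in a finite extension $K$ of $\Q_p$. Write $H$ for the CM field cut out by $\chi$, and $R$ for the set of primes of $F$ above $p$ that split completely in $H$. For each $\fp\in R$ choose an $F$-embedding $H\subset F_\fp$. In the tensor product of $K$ with the $\fp$-units of $H$, the $\chi^{-1}$-eigenspace for $\Gal(H/F)$ is a line. Let $u_\fp$ be a generator.

Any continuous homomorphism $F_\fq^*\to K$ with $\fq\in R$ can be evaluated on $u_\fp$. The homomorphisms $o_\fq=\ord_\fq$ and $\ell_\fq=\log_p\circ\N_{F_\fq/\Q_p}$ give Gross's regulator matrix
\[
\sM_p(\chi)=\left(-\frac{\ell_\fq(u_\fp)}{o_\fp(u_\fp)}\right)_{\fp,\fq\in R}.
\]
The Gross--Stark conjecture, proved in \cite{ddp,ven,dkv}, relates its determinant to the derivative of order $\#R$ of a $p$-adic $L$-function.

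Dasgupta and Spie\ss\ \cite{ds} proposed that much more of the matrix is determined analytically. Let $E_R^*$ be the group of totally positive $R$-units of $F$, let $\vartheta$ generate its top homology, and put $F_R=\prod_{\fp\in R}F_\fp$. Values of Shintani zeta functions at $s=0$ define the Eisenstein cocycle
\[
\kappa_\chi\in H^{n-1}(E_R^*,\Meas(F_R,K)).
\]
A tuple $\psi=(\psi_\fp)_{\fp\in R}$ of continuous homomorphisms $\psi_\fp\colon F_\fp^*\to K$ defines a class $c_\psi\in H^{\#R}(E_R^*,C_c(F_R,K))$. Both constructions are recalled in \S\ref{s:eis}. Our main result is the most general formula conjectured in their paper \cite[Remark 3.3]{ds}.

\begin{theorem}\label{t:main}
For all $F$, $\chi$, $p$ and $\psi$ we have
\[
\frac{c_\psi\cap(\kappa_\chi\cap\vartheta)}{c_o\cap(\kappa_\chi\cap\vartheta)}
=\det\left(\frac{\psi_\fq(u_\fp)}{o_\fp(u_\fp)}\right)_{\fp,\fq\in R}.
\]
\end{theorem}

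For $J\subset R$, write $c_{\ell,J}$ for the class $c_\psi$ with $\psi_\fp=\ell_\fp$ on $J$ and $\psi_\fp=o_\fp$ off $J$. This choice and the choice $\psi_\fp=to_\fp+\ell_\fp$ give the following.

\begin{cor}\label{c:minors}
Conjectures 3.1 and 3.2 of \cite{ds} are true. That is, for all $J\subset R$ and $t\in K$,
\begin{align*}
\det\bigl(\sM_p(\chi)_{\fp,\fq}\bigr)_{\fp,\fq\in J}
&=(-1)^{\#J}\,\frac{c_{\ell,J}\cap(\kappa_\chi\cap\vartheta)}{c_o\cap(\kappa_\chi\cap\vartheta)},\\
\det\bigl(t-\sM_p(\chi)\bigr)
&=\frac{c_{to+\ell}\cap(\kappa_\chi\cap\vartheta)}{c_o\cap(\kappa_\chi\cap\vartheta)}.
\end{align*}
\end{cor}

The case $J=R$ was deduced in \cite{ds} from \cite{dkv}. For $\#J=1$ the conjecture was matched with Dasgupta's formula for Brumer--Stark units \cite{das}: in \cite{ds} for $n=2$, by Honnor \cite{h1} for $n=3$, and by Dasgupta, Honnor and Spie\ss\ \cite{dhs} in general. Dasgupta and Kakde \cite[Theorem 1.6]{dk} proved that formula up to roots of unity under the hypothesis
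\begin{equation}\tag{$*$}
p\text{ is odd and }H\cap F(\mu_{p^\infty})\text{ is totally real.}
\end{equation}
Honnor \cite{h2} treats the root of unity under the same hypothesis. A related formula in higher rank was conjectured by Hirose \cite{hir}.

The argument of \cite{das,dk} uses auxiliary primes that do not split completely in $H$ and have norm congruent to $1$ modulo a large power of $p$. There are no such primes when $H\subset F(\mu_{p^\infty})$. Our proof does not need them, so it also removes $(*)$ from the theorem of Dasgupta and Kakde.

\begin{cor}\label{c:bs}
Let $F\ne\Q$, let $H'/F$ be a finite abelian CM extension, and let $\fp$ be any prime that splits completely in $H'$. The three analytic formulas compared in \cite{dhs} give the Brumer--Stark unit of $H'$ at $\fp$, and each of its conjugates, up to a root of unity in $F_\fp^*$.
\end{cor}

We do not determine this root of unity, and we say nothing about the non-vanishing of $\det\sM_p(\chi)$.

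The main step is to construct a $p$-adic Hilbert modular form whose $q$-expansion has the shape
\[
c_\psi\cap(\kappa_\chi\cap\vartheta)\ \pm\ 2^n\sum_{\nu\gg0}\Bigl(\prod_{\fp\in R}\psi_\fp(\nu)\Bigr)\sigma_\chi(\nu)\,q^\nu ,
\]
where $\sigma_\chi$ is a divisor sum away from $R$. The $\psi_\fp$ need not come from a global character, so we cannot simply differentiate Eisenstein families. We define the form modulo $p^m$, using the cohomology of an ordinary abelian scheme with torsion points removed (\S\ref{s:form}). If its constant term vanishes, Ribet's method shows that $\det(\psi_\fq(u_\fp))=0$ (\S\ref{s:proof}). Both sides of Theorem~\ref{t:main} are multilinear in $\psi$, so this implication suffices.

Several ideas come from earlier work. Darmon, Pozzi and Vonk \cite{dpv} use a similar series, with the logarithm of a unit as constant term, when $F$ is quadratic and $p$ is inert. Our cohomology class is a dual variant, modulo $p^m$, of the equivariant coherent class of Kings and Sprang \cite{ks}, which is studied over Hilbert modular varieties in \cite{gs}. Cones appear as \v Cech cocycles on a torus in \cite{bhyy}, and cocycles of elliptic functions appear in \cite{bcg}. The determinant argument of \S\ref{ss:det} is adapted from \cite{dkv}.

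\section{The Eisenstein Cocycle}\label{s:eis}

If $F=\Q$, then $R\subset\{p\}$ and $\psi_p$ is a combination of $o_p$ and $\ell_p$, so Theorem~\ref{t:main} follows from \cite[Theorem 4.1]{ds}. We assume from now on that $n\ge2$.

Let $\cO$ be the ring of integers of $K$; we may enlarge $K$ freely. Let $S$ be the set of primes dividing $p$ or the conductor of $\chi$. Reciprocity maps send uniformizers to arithmetic Frobenius elements. We regard $\chi$ and the $p$-adic cyclotomic character as characters of the finite ideles $\A_f^*$. Thus $\cyc(x)=\N(x\cO_F)/\N(x_p)$, and $\chi(a)=\cyc(a)=\sgn\N a$ for $a\in F^*$.

\subsection{Definitions}

For the sake of Corollary~\ref{c:bs} we work with any non-empty subset $V\subset R$. Let $\Gamma\cong\Z^{n-1+\#V}$ be the group of totally positive $V$-units, and let $\vartheta$ generate $H_{n-1+\#V}(\Gamma,\Z)$. Choose a prime $\lambda$ whose norm is a prime number $l\ge n+2$ lying below no element of $S$. Define $w=\prod_{v\notin V}w_v$ on $\A_f^V$ by
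\[
w_v=\chi_v^{-1}1_{\cO_v^*}\quad(v\in S-R),\qquad
w_\lambda=1_{\cO_\lambda}-l\,1_{\lambda\cO_\lambda},\qquad
w_v=1_{\cO_v}\quad\text{otherwise}.
\]

For $\gamma=(\gamma_1,\dots,\gamma_n)$ in $F\subset\R^n$, let $C(\gamma)$ be the open cone it spans and $\sgn\gamma\in\{0,\pm1\}$ the sign of its determinant. Let $C^*(\gamma)$ be this cone with the faces prescribed in \cite[\S2]{ds} adjoined. For totally positive $\gamma_i$ prime to $l$ and compact open $U\subset F_V$, put
\[
\mu_w(\gamma)(U)=\sgn\gamma\sum_{a\in F\cap C^*(\gamma)\cap U}w(a)\,\N a^{-s}\Big|_{s=0}.
\]
These are $\cO$-valued measures and satisfy the cocycle relation in $\gamma$ \cite{cdg}. Let the $x_i\in(\A_f^V)^*$ be ideles prime to $l$ representing the narrow class group of the $V$-integers, and set
\[
\kappa(w)=\sum_i\chi(x_i)\,[\mu_{w(x_i\,\cdot)}]\in H^{n-1}(\Gamma,\Meas(F_V,K)).
\]
For $V=R$ this is $\kappa_\chi$. (The smoothing is that of \cite[\S\S3.2, 3.3]{ds}. The corresponding display in \S2 of the arXiv version is misprinted.)

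Suppose a function $h$ on $F$ is supported on a lattice and has periods $N\gamma_1,\dots,N\gamma_n$. Its generating series on the cone is a rational function:
\begin{equation}\label{e:sh}
\Sh_\gamma(h)(t)=\sgn\gamma\sum_{a\in C(\gamma)}h(a)t^a
=\sgn\gamma\ \frac{\sum_{a\in\sum_i(0,N]\gamma_i}h(a)t^a}{\prod_i(1-t^{N\gamma_i})}.
\end{equation}
On $\cO_\lambda$ we have $w_\lambda(a)=-\sum_\zeta\zeta^a$, where $a\mapsto\zeta^a$ runs over the non-trivial characters of $\cO_F/\lambda$. If the $\gamma_i$ are totally positive, and they, $N$ and the lattice are prime to $l$, then Shintani's formula reads
\begin{equation}\label{e:cn}
\sgn\gamma\sum_{a\in C(\gamma)}h(a)w_\lambda(a)\,\N a^{-s}\Big|_{s=0}=-\sum_\zeta\Sh_\gamma(h)(\zeta).
\end{equation}

An element $g\in F_\fp^*$ acts on functions by $(gh)(a)=h(g^{-1}a)$. The function $(1-g)(\psi_\fp1_{\cO_\fp})$ on $F_\fp^*$ is constant near $0$. As $g$ varies it defines a class $c_{\psi_\fp}\in H^1(F_\fp^*,C_c(F_\fp,K))$. Let $c_\psi$ be the cup product of these classes over $\fp\in V$, in a fixed order, and put
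\[
I_w(\psi)=\kappa(w)\cap(c_\psi\cap\vartheta).
\]
This equals $c_\psi\cap(\kappa(w)\cap\vartheta)$ up to a sign independent of $\psi$.

\begin{lemma}\label{l:euler}
The value $I_w(\psi)$ does not depend on the $x_i$. If $v\nmid l$ and $w_v=1_{\cO_v}$, then replacing $w_v$ by $1_{\cO_v}-c\,1_{v\cO_v}$ multiplies $I_w$ by $1-c\chi(v)$. This may be done at several primes in succession.
\end{lemma}

\begin{proof}
We have $\chi(z)w(z\,\cdot)=w$ for unit ideles $z$. For totally positive $g\in F^*$ prime to $l$, we have $\mu_{w(g\,\cdot)}(\gamma)(U)=\mu_w(g\gamma)(gU)$. The cocycles $\mu_w(g\gamma)$ and $\mu_w(\gamma)$ are cohomologous by the prism homotopy, and $g\in F_V^*$ acts trivially on $c_\psi$. This proves the first assertion. It follows that $I_{w(x\,\cdot)}=\chi(x)^{-1}I_w$ for any idele $x$ prime to $l$. Take $x$ to be the inverse of a uniformizer at $v$.
\end{proof}

Smoothing at two primes shows that a change of $\lambda$ multiplies $I_w$ by a non-zero constant. Theorem~\ref{t:main} is the case $V=R$ of the next statement.

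\begin{theorem}\label{t:V}
Put $D(\psi)=\det(\psi_\fq(u_\fp)/o_\fp(u_\fp))_{\fp,\fq\in V}$. Then $I_w(o)\ne0$ and $I_w(\psi)=I_w(o)D(\psi)$.
\end{theorem}

We will prove the following proposition in \S\ref{s:proof}.

\begin{prop}\label{p:key}
If $I_w(\psi)=0$, then $D(\psi)=0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:V}]
Since $D(o)=1$, the proposition gives $I_w(o)\neq0$. Fix all but one of the $\psi_\fp$. Then $I_w$ and $D$ are linear forms in the remaining one, and the kernel of the first lies in the kernel of the second. Hence the rational function $D/I_w$ is independent of each $\psi_\fp$, so it is constant.
\end{proof}

For Proposition~\ref{p:key} we may assume that every $\psi_\fp$ is non-zero and $\cO$-valued.

\subsection{Auxiliary choices}\label{ss:aux}

Fix a $\Gamma$-invariant triangulation of $\Gamma\otimes\R$ with vertex set $\Gamma$. Its chain complex $P_\bullet$ is a finite free $\Z[\Gamma]$-resolution of $\Z$. We identify a simplex $\sigma$ with the tuple of its vertices. Fix a $\Q$-basis $\Sigma$ of $F$ that contains $1$ and consists of totally positive elements. Fix also a set $\Sigma'\subset F^*$ representing the $2^n$ signatures.

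Choose $\lambda$ with $\chi(\lambda)\ne1$ and $l$ large. Specifically, we require that $l$ be unramified in $F$, that $\Sigma$ be a $\Z_{(l)}$-basis of $\cO_F\otimes\Z_{(l)}$ consisting of units of that ring, and that the Hilbert moduli problem of level $\Gamma_1(\lambda)$ be rigid.

Next choose $\lambda'$ of large prime norm $l'\ne l$, with $\chi(\lambda')\ne1$. Call $a\in F$ \emph{general} if $\ord_{\lambda'}a=-1$ and $a$ is integral at the other primes above $l'$. For $l'$ large enough:
\begin{equation}\label{e:general}
\parbox{0.8\textwidth}{no general element lies in a proper subspace of $F$ spanned by a subset of $\sigma\Sigma\cup\sigma\Sigma'$, for any simplex $\sigma$.}
\end{equation}
Indeed, $\Gamma$ preserves the general elements, and there are finitely many such subspaces modulo $\Gamma$. Each lies in a hyperplane $\Tr(ca)=0$ with $c\in F^*$. If $c$ is prime to $l'$ and $a$ is general, then $\ord_{l'}\Tr(ca)=-1$.

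From now on we replace $w_{\lambda'}$ by $1_{\cO_{\lambda'}^*}$. By Lemma~\ref{l:euler} this does not affect Proposition~\ref{p:key}. Let $\fn_0$ be $\lambda'$ times the prime-to-$p$ part of the conductor of $\chi$, and put $\fn=\lambda\fn_0$. Then $\chi_v\ne1$ for every $v\mid\fn$. We assume that $\cO$ contains the roots of unity of order $\N\fn$.

\subsection{A cocycle in two variables}

Let $F_\fp^*$ act on functions on $F_\fp^2$ by $(g\phi)(a,b)=\phi(g^{-1}a,gb)$. Let $\partial_\fp\in H^1(F_\fp^*,C_c(F_\fp^*,\Z))$ be the class of $g\mapsto(1-g)1_{\cO_\fp}$. For $\fp\in V$ put $W_\fp=\psi_\fp1_{\cO_\fp}$, a function on $F_\fp^*$.

\begin{lemma}\label{l:two}
There is a class $\tilde c_\fp\in H^1(F_\fp^*,C_c(F_\fp^2,\cO))$ whose restriction to the axis $b=0$ is $c_{\psi_\fp}$, and whose restriction to each hyperbola $ab=z\ne0$, parametrized by $a$, is $W_\fp(z)\partial_\fp$.
\end{lemma}

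\begin{proof}
For $a\neq0$, put $\phi_+(a,b)=W_\fp(a)$ if $b\in\cO_\fp$, and $\phi_+(a,b)=W_\fp(ab)$ otherwise. For $b\neq0$, put $\phi_-(a,b)=\phi_+(b,a)$. Where $ab\ne0$ we have $\phi_++\phi_-=W_\fp(ab)$, which is invariant. So $(1-g)\phi_+$ and $-(1-g)\phi_-$ glue to a continuous function on $F_\fp^2-\{0\}$. It equals $\psi_\fp(g)$ near the origin. It vanishes for large $b$ by the first expression, and for large $a$ by the second. This is the required cocycle. Indeed, $\phi_+(a,0)=W_\fp(a)$, and $\phi_+(a,z/a)-W_\fp(z)1_{\cO_\fp}(a)$ has compact support in $F_\fp^*$.
\end{proof}

Taking the cup product over $\fp\in V$ and capping with $\vartheta$, we obtain
\[
\vartheta_\psi\in H_{n-1}(\Gamma,C_c(F_V^2,\cO)).
\]

\section{A $p$-adic Hilbert Modular Form}\label{s:form}

In this section $m\ge1$ is fixed and $\Lambda=\cO/p^m$. Write $F_p=F\otimes\Q_p$ and $\cO_p=\cO_F\otimes\Z_p$. Let $\cT$ be the torus with character group $\cO_F$, whose characters we write as $t^a$. Let $\bp$ be the idele equal to $p$ above $p$ and to $1$ elsewhere.

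\subsection{Classical forms and rules modulo $p^m$}

We use the algebraic theory of Hilbert modular forms \cite{rap,katz}. Let $Y_M/\cO$ classify $\fc$-polarized Hilbert--Blumenthal abelian schemes $A$ with $\cO_F$-linear level structures
\[
\iota\colon\cT[\fn p^M]\hookrightarrow A,\qquad
\jmath\colon p^{-M}\cO_F/\cO_F\cong A[p^M]/\iota(\cT[p^M]).
\]
Here $\fc$ runs over representatives, prime to $\fn p$, of the narrow class group. Let $\omega$ be the determinant of the Hodge bundle. For even $k$, a \emph{classical form} of weight $k$ and level $M$ is a section of $\omega^k$ on $Y_M\otimes K$ that is invariant under scaling the polarization by totally positive units. These are the Hilbert modular forms of parallel weight $k$ for the subgroup of $\mathrm{GL}_2(\widehat\cO_F)$ defined by $c\equiv0$, $d\equiv1\pmod{\fn p^M}$ and $a\equiv1\pmod{p^M}$.

For $x,y\in\A_f^*$ put $\fa=x^{-1}\cO_F$ and $\fb=y^{-1}\cO_F$. Consider the Tate object
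\[
A_{x,y}=\Hom(\fa,\G_m)/q^{\fb},
\]
where $q^b$ is the point $a\mapsto q^{ab}$. Its level structure $\iota$ is dual to $a\mapsto xa$, and $\jmath(y_pb)=q^{-b}$. An oriented basis $(a_i)$ of $\fa$ gives the generator $\omega_\fa=\bigwedge d\log t^{a_i}$ of $\omega$. The $q$-expansions of a form $f$ with respect to these generators can be written
\[
f(A_{x,y})=W_f^0(x,y)+\sum_{\nu\gg0}W_f(x,\nu y)\,q^\nu .
\]
They determine $f$, and $W_f(x,y)=0$ unless $xy$ is integral. Let $\varpi_v$ denote a uniformizer at $v$. For $xy$ integral, the Hecke operators act by
\begin{equation}\label{e:hecke}
\begin{aligned}
(T_vW)(x,y)&=W(x,\varpi_vy)+\N v^{k-1}W(x/\varpi_v,y)&&(v\nmid\fn p),\\
(S_vW)(x,y)&=\N v^{k-1}W(x/\varpi_v,\varpi_vy)&&(v\nmid\fn p),\\
(U_zW)(x,y)&=W(x,zy)&&(v\mid\fn p,\ 0\ne z\in\cO_v).
\end{aligned}
\end{equation}
They act on $W^0$ by the same formulas, for all $x,y$.

A \emph{test object} over a $\Lambda$-algebra $B$ is an abelian scheme $A/B$ of dimension $n$ with $\cO_F$-action, together with $\cO_F$-linear maps $\iota\colon\cT[\fn p^\infty]\hookrightarrow A$ and $\alpha\colon F_p/\cO_p\to A(B)$ that identify $A[p^\infty]$ with $\cT[p^\infty]\times F_p/\cO_p$. A \emph{rule} $\theta$ assigns an element of $B$ to each isomorphism class of test objects, compatibly with base change.

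Rules have $q$-expansions, as follows. The map $A\mapsto A/\cT[p]$ is an affine endomorphism of $\varprojlim_MY_M\otimes\Lambda$, since it lifts Frobenius up to an automorphism. The inverse limit along it classifies sequences $(A_j)_{j\ge0}$ with $A_j=A_{j+1}/\cT[p]$. The images of the $A_j[p^j]$ split $A_0[p^\infty]$, so $A_0$ is a test object. The function $\theta(A_0)$ on this limit comes from a finite stage. That is,
\begin{equation}\label{e:descent}
\theta(A_0)=f(A_j)\quad\text{for some $j$, $M$ and some function $f$ on $Y_M\otimes\Lambda$.}
\end{equation}
Since $A_{\bp x,y}/\cT[p]=A_{x,y}$, we obtain expansions $\theta(A_{x,y})=f(A_{\bp^jx,y})$, and hence functions $W_\theta^0$ and $W_\theta$.

\begin{lemma}\label{l:lift}
Put $c_0=2^n\#(\cO_F/\fn)^*$. Let $\theta$ be a rule with $W_\theta^0=0$. Then there are $j\ge0$ and a classical form $g$, of weight $k\geq4$ divisible by $2(p-1)p^m$, such that $W_g$ is $\cO$-valued and
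\[
W_g^0=0,\qquad W_g(x,y)\equiv c_0W_\theta(\bp^{-j}x,y)\pmod{p^m}.
\]
\end{lemma}

\begin{proof}
Take $f$ as in (\ref{e:descent}). Let $\overline X\to X^*$ be a toroidal and the minimal compactification of $Y_0$ (\cite{rap,chai,dim}; see \cite[\S2]{dia} for ramified $p$). As $\omega$ is ample on the projective scheme $X^*$, an even power of the Hasse invariant lifts to a section $h$, and $X^*[1/h]$ is affine.

By the Weil pairing, $Y_M$ is a union of copies, indexed by $(\cO_F/p^M)^*$, of the scheme of embeddings of $\cT[p^M]$ in the universal abelian scheme over $Y_0$. Using the semi-abelian scheme over $\overline X$, extend $Y_M$ to a separated \'etale $\overline X$-scheme $\overline Y$. It is finite over the completion of $\overline X$ along the boundary, and $\overline Y\otimes\Lambda$ is finite over $\overline X[1/h]\otimes\Lambda$. By Zariski's main theorem, $\overline Y$ is open in a finite $\overline X$-scheme $Y^+$. Hence $\overline Y\otimes\Lambda$ is open and closed in $Y^+[1/h]\otimes\Lambda$. Let $\sI$ be the ideal of the boundary components of $\overline Y$ belonging to the cusps $A_{x,y}$. By Koecher's principle and extension by zero, $f$ is a section of $\sI/p^m\sI$ on $Y^+[1/h]$.

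This section lifts to $\sI$. By the theorem on formal functions, it is enough to check this after completing above each closed point of $X^*[1/h]\otimes\Lambda$. Away from the cusps it is clear, because $Y^+\to X^*$ is finite there. Above a cusp, $f$ is zero outside $\overline Y$. Along each boundary component of $\overline Y$ it is a $q$-series invariant under a group of units. This group fixes $q^0$ and permutes the other monomials freely, up to roots of unity. Such a series lifts to $\cO$ orbit by orbit, with constant term zero where required.

Multiply the lift by a sufficiently divisible power of $h$, whose $q$-expansions are $1$ modulo $p^m$. We get a section of $\omega^k$ on $Y_M$. The totally positive units act on $Y_M$ through a finite group, which permutes the copies above with stabilizers of order dividing $c_0$. Keep the section on one copy in each orbit, and sum its translates. The expansions of $f$ do not depend on the polarization, so an integer multiple of this sum is the required $g$.
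\end{proof}

\subsection{The construction}

Let $A/B$ be a test object. We use Godement resolutions $\sG^\bullet$ of structure sheaves, which are functorial for pull-back. Let $\Gamma^+$ be the monoid of totally positive elements of $\cO_F$ dividing a power of $p$. It acts by pull-back on
\[
\varinjlim_{l\nmid N}\sG^\bullet(A-A[N])\qquad\text{and}\qquad\varinjlim_{l\nmid N}H^n_{A[N]}(A,\sO).
\]
Let $\cC$ and $\cH$ be the direct limits of these two objects along $[p]^*$. The group $\Gamma$ acts on $\cC$ and $\cH$.

Let $e$ be the identity minus the average of the translations by $\cT[\lambda']$. This idempotent commutes with $\Gamma^+$. Translations act trivially on $H^i(A,\sO)$, so $e$ kills these groups. Also $A[N]$ is affine and regularly immersed of codimension $n$, so $H^i_{A[N]}(A,\sO)=0$ for $i\ne n$. Therefore $e\cC$ has cohomology only in degree $n-1$, where it is $e\cH$.

The non-zero sections $\zeta$ of $\cT[\lambda]$ avoid every $A[N]$, and $\Gamma^+$ permutes them. So $\sum_\zeta\zeta^*$ is a $\Gamma$-invariant map from $\cC$ to $\sG^\bullet(\Spec B)$. Together with the augmentation of $P_\bullet$, it gives
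\begin{equation}\label{e:link}
H_{n-1}(\Gamma,e\cH)=H^0(P_\bullet\otimes_\Gamma e\cC)\longrightarrow B.
\end{equation}

We now produce elements of $\cH$. Let $h$ be a function on $\cO_F/\fn_0p^j$. By local duality there is a unique class $\xi_h\in H^n_{\cT[\fn_0p^j]}(\cT,\sO)$ with
\begin{equation}\label{e:xi}
\Res(\xi_h\,t^{-a}\,\omega_{\cO_F})=h(a)\qquad(a\in\cO_F).
\end{equation}
For $g\in\Gamma^+$ we have $g^*\xi_h=\xi_{gh}$, where $(gh)(a)=h(a/g)$ is extended by zero. It suffices to check this in characteristic zero. There $\xi_h$ is a combination of the simple polar classes $\delta_z$ of residue $1$ at torsion points $z$, and $g^*\delta_z=\N g^{-1}\sum_{gz'=z}\delta_{z'}$. The formula follows from orthogonality of characters.

Since $p$ is nilpotent in $B$, the map $\iota$ identifies the completions of $\cT$ and $A$ along $\cT[\fn_0]$. Thus $\xi_h$ gives a local cohomology class on $A$. Let $\cS$ be the module of locally constant, compactly supported $\Lambda$-valued functions $\phi(a,b)$ of $a\in\cO_F/\fn_0\times F_p$ and $b\in F_p$, with $(g\phi)(a,b)=\phi(g^{-1}a,gb)$. Let $\cS_0$ consist of those supported on $a_p\in\cO_p$ and periodic in $b$ modulo $\cO_p$. For $\phi\in\cS_0$ put
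\[
\xi(\phi)=\sum_{b\in F_p/\cO_p}\bigl(\text{the translate of $\xi_{\phi(\cdot,b)}$ to $\alpha(b)$}\bigr).
\]
This map is $\Gamma^+$-equivariant. As $\cS$ is the direct limit of $\cS_0$ along the action of $p$, it extends to a $\Gamma$-map $\xi\colon\cS\to\cH$. Under $\xi$, the idempotent $e$ corresponds to multiplication by the characteristic function of $a\notin\lambda'$. Composing with (\ref{e:link}) we obtain
\[
\Theta_A\colon H_{n-1}(\Gamma,e\cS)\longrightarrow B,
\]
compatibly with base change.

Map $C_c(F_V^2,\cO)$ to $e\cS$ by reducing modulo $p^m$ and multiplying by the $\Gamma$-invariant function
\[
\prod_{v\mid\fn_0p,\ v\notin V}w_v(a)\prod_{v\mid p,\ v\notin V}1_{\cO_v}(b).
\]
Then $\theta(A)=\Theta_A(\vartheta_\psi)$ is a rule. Choose the $x_i$ integral and trivial at the primes dividing $\fn pll'$. The natural isogeny $A\otimes x_i\cO_F\to A$ makes its source a test object, and $A_{x,y}\otimes x_i\cO_F=A_{xx_i,y/x_i}$. The form we want is the rule
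\[
E(A)=\sum_i(\chi\cdot\cyc)(x_i)\ \theta(A\otimes x_i\cO_F).
\]

\subsection{The $q$-expansion}

For $v\notin V$ and $z\in F_v^*$ put
\[
W_v(z)=\sum_{z'\in F_v^*/\cO_v^*}\chi_v(z')\,w_v(z')\,1_{\cO_v}(z/z').
\]
This vanishes off $\cO_v$. On $\cO_v$ it equals $1$ if $v\in(S-R)\cup\{\lambda'\}$, it equals $1+(1-l)\sum_{i=1}^{\ord z}\chi(\lambda)^i$ if $v=\lambda$, and it equals $\sum_{i=0}^{\ord z}\chi(v)^i$ otherwise. Recall that $W_\fp=\psi_\fp1_{\cO_\fp}$ for $\fp\in V$.

\begin{theorem}\label{t:qexp}
Modulo $p^m$, and with signs independent of $x$ and $y$,
\[
W_E^0(x,y)=\pm\frac{I_w(\psi)}{(\chi\cdot\cyc)(x)},\qquad
W_E(x,y)=\pm\frac{2^n}{(\chi\cdot\cyc)(x)}\prod_vW_v(x_vy_v).
\]
\end{theorem}

It suffices to compute $E(A_{x,y})$ after scaling $x$ and $y$ by totally positive elements. We therefore assume that $x$ and $y$ are prime to $l$, that $\ord_{\lambda'}x=1$, and that $x$ is a unit at the other primes above $l'$.

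Take a totally positive $\mu\in F$ prime to $l$, and put $\langle a,b\rangle=\Tr(\mu ab)$. Let $A$ be the specialization of $A_{x,y}$ under $q^\nu\mapsto q^{\Tr(\mu\nu)}$. It is a test object over $\bigcup_d\Lambda((q^{1/d}))$, with $\alpha(y_pb)=q^{-b}$. For $\phi\in e\cS$ and $b\in\fb[1/p]$, let $\phi_b$ be the function $a\mapsto\phi(xa,y_pb)$ on $\fa[1/p]$, extended by zero. It is supported on general elements. For a simplex $\sigma$ and an $n$-tuple $\gamma$ in $\sigma\Sigma$, put
\[
f_\gamma(\phi)(t)=\sum_{b\in\fb[1/p]}\Sh_\gamma(\phi_b)(tq^b).
\]

\begin{prop}\label{p:tate}
If $z=\sum\sigma\otimes\phi_\sigma$ is a cycle in $P_{n-1}\otimes_\Gamma e\cS$, then
\[
\Theta_A(z)=\pm\,\cyc(x)^{-1}\sum_\sigma\sum_\zeta f_\sigma(\phi_\sigma)(\zeta),
\]
with a sign depending only on $n$.
\end{prop}

\begin{proof}
Throughout, $N$ is a sufficiently divisible integer prime to $l$. For $g\in\sigma\Sigma$, the character $t^{Ng}$ defines a homomorphism from $A$ to the Tate curve $\G_m/q^\Z$. Let $U_{Ng}$ be the complement of its kernel. It contains every $\zeta$. The pairing of $\fa$ with $\fb$ is perfect at $l$. So if $g$ runs over a translate of $\Sigma$ by $\Gamma$, or a finite union of such translates, the kernels meet in a finite subgroup of order prime to $l$. As $N$ varies, these subgroups are cofinal with the $A[N]$. In the first three steps we take $\phi\in e\cS_0$.

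\emph{Step 1: $f_\gamma(\phi)$ is regular on $\bigcap_iU_{N\gamma_i}$.}
We may assume that $\gamma$ is a basis. Lift $\phi$ to an $\cO$-valued function with the same support. By (\ref{e:general}), each $a$ in the numerator of (\ref{e:sh}) is $\sum s_iN\gamma_i$ with $0<s_i<1$. The term indexed by $b$ is thus a combination of products $\prod_i X_i^{s_i}/(1-X_i)$, where $X_i=(tq^b)^{N\gamma_i}$. Its order in $q$ is at least
\begin{equation}\label{e:bound}
\delta\sum_i|\langle\gamma_i,b\rangle|-O(1)
\end{equation}
for $t$ in a fixed polyannulus, after clearing the finitely many polar factors that vanish there. Here $\delta>0$ depends only on $\gamma$ and $\fa$. Since $b$ lies in a lattice, the series converges to a $q^\fb$-periodic meromorphic function. By rigid GAGA it is a section of $\sO(Z)$ over $K((q^{1/d}))$ for some $d$, where $Z$ is the sum of the $n$ kernels.

The divisor $Z$ is relatively ample over $\cO((q^{1/d}))$. Hence $H^0(A,\sO(Z))$ is projective and commutes with base change. Its map to jets of high order at the origin is injective on every fibre, and so is split injective. The Taylor coefficients of $f_\gamma(\phi)\prod_i(1-t^{N\gamma_i})$ at $t=1$ lie in $\cO((q^{1/d}))$. Therefore the section is integral, and we may reduce it modulo $p^m$.

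\emph{Step 2: the $f_\gamma(\phi)$ form a \v Cech cocycle.}
Vectors $\gamma_0,\dots,\gamma_n$ in an open half-space satisfy
\begin{equation}\label{e:cone}
\sum_i(-1)^i\sgn(\gamma^{(i)})\,1_{C(\gamma^{(i)})}(a)=0,\qquad
\gamma^{(i)}=(\gamma_0,\dots,\widehat{\gamma_i},\dots,\gamma_n),
\end{equation}
whenever $a$ lies in no proper subspace spanned by some of them. By (\ref{e:general}), $f(\phi)=(f_\gamma(\phi))_\gamma$ is therefore an alternating $(n-1)$-cocycle for the open sets $U_{Ng}$, $g\in\sigma\Sigma$. The substitution $(a,b)\mapsto(ga,b/g)$ gives $g^*f_\gamma(\phi)=f_{g\gamma}(g\phi)$ for $g\in\Gamma^+$. Also $f_{p\gamma}=f_\gamma$ and $ef(\phi)=f(\phi)$.

\emph{Step 3: the class of $f(\phi)$ in $e\cH$ is $\pm\,\cyc(x)\xi(\phi)$.}
We may restrict to the subcover given by a single translate $\gamma$ of $\Sigma$. The intersection of the $n$ kernels is a disjoint union of translates $q^{-b}Z_0$, where $Z_0=\Hom(\fa/\sum\Z N\gamma_i,\G_m)$. Along $q^{-b}Z_0$, each term indexed by $b'\ne b$ lacks at least one of the $n$ polar factors, so contributes nothing to local cohomology. After translation, the remaining term is the fraction (\ref{e:sh}) for $\phi_b$. Its total residue against $t^{-a}\omega_\fa$ is $(-1)^n\phi_b(a)$, as one sees by summing over the points of $Z_0$ in characteristic zero. On the other hand, $\iota$ identifies $\omega_{\cO_F}$ with $\N(x_p)^{-1}\N\fa^{-1}\omega_\fa=\cyc(x)\,\omega_\fa$. The claim follows from (\ref{e:xi}).

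\emph{Step 4: evaluation.}
Let $\cC_\sigma$ be the total \v Cech complex of $\sG^\bullet$ for the open sets $U_{Ng}$, $g\in\sigma\Sigma$, in the limit over $N$ and along $[p]^*$. Restriction $\cC\to\cC_\sigma$ is a quasi-isomorphism. Using the restrictions from a simplex to its faces, form the total complex $\cC'=(\bigoplus_\sigma e\cC_\sigma)_\Gamma$. Filtering by the dimension of $\sigma$ shows that $P_\bullet\otimes_\Gamma e\cC\to\cC'$ is a quasi-isomorphism.

Since $1\in\Sigma$, a cochain $c\in\cC_\sigma$ has a component $c(\sigma)$ at the tuple $\sigma$. The \v Cech differential satisfies $(\delta c)(\sigma)=c(\partial\sigma)$. So, with the usual signs, $(\sigma,c)\mapsto\sum_\zeta\zeta^*c(\sigma)$ is a chain map on $\cC'$. It extends the map defining (\ref{e:link}).

By Step 2, $f$ extends to a $\Gamma$-equivariant family of maps from $e\cS$ to cocycles in the $e\cC_\sigma$, compatible with restriction to faces. Hence $\sum(\sigma,f(\phi_\sigma))$ is a cycle in $\cC'$. By Step 3 it represents $\pm\,\cyc(x)\xi(z)$. Applying the chain map gives the formula.
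\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:qexp}]
Represent $\vartheta_\psi$ modulo $p^m$ by $\sum\sigma\otimes\phi_\sigma$, with $\phi_\sigma\in C_c(F_V^2,\Lambda)$. Choose $\mu_\infty\in\R_{>0}^n$ such that $b\mapsto\Tr(\mu_\infty b)$ is injective on $F$. For $b\neq0$, let $\sigma^b$ be obtained from $\sigma$ by changing the sign of each vertex $g$ with $\Tr(\mu_\infty gb)<0$. By (\ref{e:general}) and the identity $(1-X)^{-1}=-X^{-1}(1-X^{-1})^{-1}$, we have $\Sh_\sigma(\phi_b)=\Sh_{\sigma^b}(\phi_b)$. For $\mu$ near $\mu_\infty$, the defining series of $\Sh_{\sigma^b}(\phi_b)$ converges at $\zeta q^b$.

Fix $\nu$ and let $\mu$ approach $\mu_\infty$. By (\ref{e:bound}), the terms of bounded order in Proposition~\ref{p:tate} come from $b=0$ and from a fixed finite set of pairs $(a,b)$. For $\mu$ close enough to $\mu_\infty$, the coefficient of $q^{\Tr(\mu\nu)}$ therefore collects exactly the terms with $ab=\nu$. For such $\mu$ it is also the coefficient of $q^\nu$ in $\theta(A_{x,y})$.

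For $\nu=0$ only $b=0$ contributes. By (\ref{e:cn}) and Lemma~\ref{l:two}, the constant term of $\theta(A_{x,y})$ is
\[
\pm\,\cyc(x)^{-1}[\mu_{w(x\,\cdot)}]\cap(c_\psi\cap\vartheta).
\]
Here we used that $x_V$ acts trivially on $c_\psi$. Summing over $i$ and using $I_{w(x\,\cdot)}=\chi(x)^{-1}I_w$ gives $W_E^0$.

For $\nu\gg0$ put $r(a)=w(xa)\prod_{v\notin V}1_{\cO_v}(y\nu/a)$, a $\Gamma$-invariant function on $F^*$. For $h\in C_c(F_V^*,\Lambda)$ put
\[
k(\sigma)(h)=\sum_{a\in F^*}\sgn(\sigma^{\nu/a})\,1_{C(\sigma^{\nu/a})}(a)\,r(a)\,h(a).
\]
The sum is finite. Indeed, the coordinates of $a$ in the basis $\sigma^{\nu/a}$ are positive and bounded below, and $\Tr(\mu_\infty\nu)$ is fixed, so the lattice point $\nu/a$ is bounded. By (\ref{e:cone}), $k$ is a cocycle. The coefficient of $q^\nu$ is $\pm\,\cyc(x)^{-1}$ times its pairing with the image of $\vartheta_\psi$ under $\phi\mapsto\phi(x_Va,y_V\nu/a)$. By Lemma~\ref{l:two} this image is
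\[
\prod_{\fp\in V}W_\fp(xy\nu)\cdot\Bigl(\bigcup_{\fp\in V}\partial_\fp\Bigr)\cap\vartheta
=\pm\prod_{\fp\in V}W_\fp(xy\nu)\cdot(\vartheta_0\otimes1_\cF).
\]
Here $\vartheta_0$ generates the top homology of the group $\Gamma_0$ of totally positive units, and $\cF$ is a fundamental domain for $\Gamma/\Gamma_0$ in $\Z^V=F_V^*/\cO_V^*$. The equality is Poincar\'e duality, because $\bigcup\partial_\fp$ is inflated from a generator of $H^{\#V}(\Z^V,\Z[\Z^V])$.

Split $k$ according to the signature of $a$, and let $s\in\Sigma'$ have that signature. By (\ref{e:general}), (\ref{e:cone}) and the prism homotopy, we may replace $\sigma$ by $\sigma s$ in this part of $k$. No signs are then changed, since $gs\nu/a$ is totally positive for $g\in\Gamma$. The kernel becomes $\sgn(\N a)\sgn(\sigma)1_{C(\sigma)}(a/s)$. Evaluated on $\vartheta_0$, the cones form a signed fundamental domain for $\Gamma_0$ \cite[Theorem 1.5]{cdg}. So the coefficient of $q^\nu$ in $\theta(A_{x,y})$ is
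\[
\pm\,\cyc(x)^{-1}\prod_{\fp\in V}W_\fp(xy\nu)\sum_{a\in F^*/\Gamma}\chi(a)\,r(a).
\]
Now replace $(x,y)$ by $(xx_i,y/x_i)$ and form the sum defining $E$. The elements $x_ia$ cover $\bigoplus_{v\notin V}F_v^*/\cO_v^*$ once for each signature. This gives the formula for $W_E$.
\end{proof}

\section{Proof of the Conjecture}\label{s:proof}

We now prove Proposition~\ref{p:key}. Assume that $I_w(\psi)=0$, and put $\psi_\fp=o_\fp$ for $\fp\in R-V$. As $o_\fq(u_\fp)=0$ for $\fq\ne\fp$, it suffices to show that
\begin{equation}\label{e:goal}
\det(\psi_\fq(u_\fp))_{\fp,\fq\in R}=0.
\end{equation}

\subsection{The Hecke algebra}

By Theorem~\ref{t:qexp}, Lemma~\ref{l:lift} applies to $E$. Apply $U_\bp^j(U_{\varpi_\lambda}-\chi(\lambda))$ to the resulting form. The first factor removes the shift by $\bp^j$, up to a unit. The second carries $W_\lambda$ to $(1-l\chi(\lambda))1_{\cO_\lambda}$. After scaling by a unit, we obtain for each $m$ a classical form $g_m$, of weight $k_m\geq4$ divisible by $2(p-1)p^m$, with $W^0_{g_m}=0$ and
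\begin{equation}\label{e:gm}
W_{g_m}(x,y)\equiv W(x,y):=\frac{c_1}{(\chi\cdot\cyc)(x)}\,1_{\cO_\lambda}(xy)\prod_{v\ne\lambda}W_v(xy)\pmod{p^m}.
\end{equation}
Here $c_1=2^nc_0(1-l\chi(\lambda))$ is non-zero and independent of $m$.

Let $\bh$ be the polynomial algebra over $\cO$ on the symbols $T_v,S_v,U_z$. It acts on functions of $(x,y)$ by (\ref{e:hecke}) with $k=0$, which agrees modulo $p^m$ with the action in weight $k_m$. Put $\cO[\epsilon]=\cO[\epsilon_\fp:\fp\in R]/(\epsilon_\fp^2)$, and define $\varphi\colon\bh\to\cO[\epsilon]$ by
\[
T_v\mapsto1+\chi(v),\qquad S_v\mapsto\chi(v),\qquad
U_z\mapsto\begin{cases}1+\epsilon_\fp\psi_\fp(z)&z\in\cO_\fp,\ \fp\in R,\\1&\text{otherwise.}\end{cases}
\]
Consider the finite free $\cO$-module of forms $g$ with the weight and level of $g_m$, with $W_g$ integral and $W_g^0=0$. Let $N_m$ be its direct summand belonging to the maximal ideal of $\bh$ determined by $\varphi$. Let $\T$ be the closure of the image of $\bh$ in $\prod_m\End_\cO(N_m)$. It is a profinite local ring.

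\begin{lemma}\label{l:phi}
The map $\varphi$ induces a continuous homomorphism $\T\to\cO[\epsilon]$.
\end{lemma}

\begin{proof}
Let $\widetilde W$ be obtained from $W$ by replacing $W_\fp$ with $1_{\cO_\fp}+\epsilon_\fp W_\fp$ for each $\fp\in R$. By (\ref{e:hecke}) we have $h\widetilde W=\varphi(h)\widetilde W$ for $h\in\bh$. Moreover $W$ is the coefficient of $\prod\epsilon_\fp$ in $\widetilde W$, and $\widetilde W(1,1)$ is $c_1$ times a unit.

The projection onto $N_m$ is given by some $h_m\in\bh$ with $\varphi(h_m)$ a unit. Suppose $hN_m\subset p^mN_m$. Then (\ref{e:gm}) shows that, for every $h'\in\bh$, the coefficient of $\prod\epsilon_\fp$ in $\varphi(h'hh_m)\widetilde W(1,1)$ is divisible by $p^m$. Since no $\psi_\fp$ is zero, $\varphi(\bh)$ has finite index in $\cO[\epsilon]$. Hence $\varphi(h)\equiv0\pmod{p^{m-c}}$ for a constant $c$ independent of $m$ and $h$.
\end{proof}

\subsection{Galois representations}

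Let $\T_0\subset\T$ be the closed subalgebra generated by the $T_v$, the $S_v$, and the $U_z$ at primes above $p$. We write $\pi$ for a system of $\T_0$-eigenvalues occurring in some $N_m\otimes\overline\Q_p$.

Recall that the classical forms of even weight $k\ge4$ decompose into irreducible generic automorphic representations, cuspidal or Eisenstein. In each of these, the functions $W_g(1,\cdot)$ lie in the Kirillov model. At a prime $v$, their germs at $0$ form a space of dimension at most $2$. If the dimension is $2$, the two characters of $F_v^*$ that occur have product $|\cdot|_v^{1-k}$, up to finite order. A vector with zero germ is killed by a power of $U_{\varpi_v}$, whereas all the $U_z$ are units on $N_m$. For $v\mid p$ at most one of the two characters has unit values. Hence $\T_0$ acts semisimply on $N_m\otimes\overline\Q_p$, and so $\T_0\subset\prod_\pi\overline\Q_p$.

Let $G$ be the Galois group of the maximal extension of $F$ unramified outside $\fn p\infty$. Choose decomposition groups $G_v$ compatible with our embeddings of $H$. Each $\pi$ has an odd semisimple representation $\rho_\pi\colon G\to\mathrm{GL}_2(\overline\Q_p)$ in which Frobenius at $v\nmid\fn p$ has trace $T_v$ and determinant $S_v$. For $\fp\mid p$, the restriction to $G_\fp$ has a one-dimensional quotient with character $\eta_\fp$, where $\eta_\fp(\rec z)=U_z$. For cuspidal $\pi$ this is \cite{wiles,hida}, and $\rho_\pi$ is irreducible. For Eisenstein $\pi$ we have
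\[
\rho_\pi=\Psi_1\oplus\Psi_2\,\cyc^{k-1},\qquad\eta_\fp=\Psi_1|_{G_\fp},
\]
with $\Psi_1,\Psi_2$ of finite order and $\Psi_2/\Psi_1$ totally even. Put $\rho=(\rho_\pi)_\pi$. By Chebotarev's theorem, $\tr\rho$ and $\det\rho$ are continuous with values in $\T_0$, and $\varphi(\tr\rho)=1+\chi$. The $\eta_\fp$ are also continuous with values in $\T_0$.

The ring $\T_0$ is noetherian. To see this, note that each $\rho_\pi$ has pro-$p$ image on the subgroup $G_H$ fixing $H$. So $\rho$ factors through a topologically finitely generated group. By the Cayley--Hamilton identity, the traces of all words in a finite set of generators are integral polynomials in finitely many traces and determinants. Each $F_\fp^*$ is also topologically finitely generated. Thus $\T_0$ is a quotient of a power series ring over $\cO$ in finitely many variables.

Fix a complex conjugation $\tau$, choose bases in which $\rho_\pi(\tau)=\mathrm{diag}(1,-1)$, and write
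\[
\rho(\sigma)=\begin{pmatrix}a(\sigma)&b(\sigma)\\c(\sigma)&d(\sigma)\end{pmatrix}.
\]
Then $2a(\sigma)=\tr\rho(\sigma)+\tr\rho(\sigma\tau)$, and similarly for $d$. So $a$ and $d$ take values in $\T_1:=\T_0[1/p]$, with $\varphi(a)=1$ and $\varphi(d)=\chi$. At an Eisenstein $\pi$ we have $b=c=0$, and $\Psi_1$ equals $a$ or $d$. The next lemma is where the vanishing of the constant terms is used.

\begin{lemma}\label{l:eis}
There is $s_0\in\T[1/p]$, with $\varphi(s_0)\in K^*$, that kills the $\pi$-eigenspace in $N_m\otimes\overline\Q_p$ for every $m$ and every Eisenstein $\pi$ with $\Psi_1=a$.
\end{lemma}

\begin{proof}
For $v\mid\fn$ we have $\chi_v\ne1$, so we can choose $\varpi_v$ with $\chi_v(\varpi_v)\ne1$. Lift $\rec\varpi_v$ to $\sigma_v\in G_v$ and put
\[
s_0=\prod_{v\mid\fn}\bigl(U_{\varpi_v}-d(\sigma_v)\bigr).
\]
Then $\varphi(s_0)=\prod(1-\chi_v(\varpi_v))\ne0$.

Let $\pi$ be as in the statement. At $v\mid\fn$ the two characters on the germs are $\Psi_{1,v}$ and $\Psi_{2,v}|\cdot|_v^{1-k}$. They are distinct, so the $\pi$-eigenspace is spanned by simultaneous eigenvectors of the $U_z$. If the second character occurs at some $v$, then $U_{\varpi_v}$ acts by $d(\sigma_v)$ and $s_0$ kills the eigenvector. Otherwise its Kirillov function is $\Psi_{1,v}1_{\cO_v}$ at every $v\mid\fn p$. It is then a multiple of the twist by $\Psi_1$ of the Eisenstein series with coefficients
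\[
\sum_{\mathfrak d\mid\fa,\ (\mathfrak d,\fn p)=1}(\Psi_2/\Psi_1)(\mathfrak d)\,\N\mathfrak d^{k-1}.
\]
That series has constant term $2^{-n}L(\Psi_2/\Psi_1,1-k)$, with the Euler factors at $\fn p$ removed. This is non-zero, so such an eigenvector does not lie in $N_m\otimes\overline\Q_p$.
\end{proof}

\subsection{The determinant}\label{ss:det}

Let $\B\subset\prod_\pi\overline\Q_p$ be the $\T_1$-module generated by the $b(\sigma)$. The products $b(\sigma)c(\sigma')=a(\sigma\sigma')-a(\sigma)a(\sigma')$ lie in $\frac14\T_0$. Finitely many elements $\sigma'_1,\dots,\sigma_N'$ suffice to generate the ideal they span in $\T_1$. At an irreducible $\rho_\pi$ some product is non-zero, so some $c(\sigma_i')$ is non-zero. At a reducible $\rho_\pi$ we have $b=0$. Hence multiplication by the $c(\sigma_i')$ embeds $\B$ in $\T_1^N$. It follows that $\B$ is finitely generated, and that $b$ is a continuous map to a finitely generated $\T_0$-submodule.

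Let $\fm$ be the kernel of $\T_1\to K[\epsilon]\to K$. The image $\bar b$ of $b$ in the finite-dimensional space $\B/\fm\B$ is continuous and satisfies
\[
\bar b(\sigma\sigma')=\bar b(\sigma')+\chi(\sigma')\bar b(\sigma).
\]
Its restriction to $G_H$ is a homomorphism, necessarily unramified outside $p$, with $\bar b(\sigma\sigma'\sigma^{-1})=\chi(\sigma)^{-1}\bar b(\sigma')$ for $\sigma\in G$ and $\sigma'\in G_H$.

For $\fq\mid p$, let $L_\fq\subset\B\oplus\T_1$ be the $\T_1$-span of the vectors
\[
v_\fq(\sigma)=\bigl(b(\sigma),\ \eta_\fq(\sigma)-d(\sigma)\bigr),\qquad\sigma\in G_\fq .
\]
Write $v'$ and $v''$ for the two coordinates of a vector $v$. At each $\pi$ there is a non-zero row vector $(X,Y)$ with $(X,Y)\rho_\pi=\eta_\fq\cdot(X,Y)$ on $G_\fq$. This gives $Xb=Y(\eta_\fq-d)$. Therefore
\begin{equation}\label{e:line}
\text{at each $\pi$, the image of $L_\fq$ lies in a line in $\overline\Q_p^{\,2}$.}
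\end{equation}
If $\fq\notin R$, choose $\sigma_0\in G_\fq$ with $\chi(\sigma_0)\ne1$. By (\ref{e:line}),
\[
(1-\chi(\sigma_0))\,\bar b(\sigma)=(1-\chi(\sigma))\,\bar b(\sigma_0)\qquad(\sigma\in G_\fq).
\]
So $\bar b$ vanishes on $G_\fq\cap G_H$.

\begin{lemma}\label{l:cft}
\textup{(a)} There is $s\in\T_1-\fm$ with $s\B\subset\sum_{\fq\in R}L_\fq'$.

\textup{(b)} For each $\fp\in R$ we have $\sum_{\fq\in R}(\bar b\circ\rec_\fq)(u_\fp)=0$.
\end{lemma}

\begin{proof}
(a) Divide $\B/\fm\B$ by the span of the $\bar b(G_\fq)$ with $\fq\in R$. In the quotient, $\bar b|_{G_H}$ is unramified everywhere, so it is zero by the finiteness of the class number. Then $\bar b$ factors through a finite group, so it is $1-\chi$ times a fixed vector. As $b(\tau)=0$, this vector is zero. The values of $\bar b$ span the quotient, which is thus zero. Now apply Nakayama's lemma.

(b) Apply Artin reciprocity over $H$ to $\bar b$ and $u_\fp$. Only primes above $R$ contribute. Since $\bar b$ and $u_\fp$ both transform by $\chi^{-1}$, the $[H:F]$ primes above a given $\fq$ contribute equally. (Compare \cite[\S2]{dkv}.)
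\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
For $\fp,\fq\in R$, write the image of $u_\fp$ in $F_\fq^*\otimes K$ as $\sum_i z_i\otimes e_i$. Lift $\rec z_i$ to $\sigma_i\in G_\fq$, and put $v_{\fq\fp}=\sum_ie_iv_\fq(\sigma_i)$. Then
\[
\varphi(v''_{\fq\fp})=\epsilon_\fq\psi_\fq(u_\fp),\qquad\varphi(L_\fq'')\subset\epsilon_\fq K[\epsilon].
\]
By Lemma~\ref{l:cft}(b) we have $\sum_\fq v'_{\fq\fp}\in\fm\B$. By Lemma~\ref{l:cft}(a) there are therefore elements $r_{\fq\fp}\in sv_{\fq\fp}+\fm L_\fq$ such that
\begin{equation}\label{e:rel}
\sum_{\fq\in R}r'_{\fq\fp}=0\qquad\text{for all }\fp\in R.
\end{equation}
Put $\Delta=\det(r''_{\fq\fp})\in\T_1$. Under $\varphi$ the row indexed by $\fq$ becomes divisible by $\epsilon_\fq$, and $\varphi(\fm)$ kills $\prod\epsilon_\fq$. Hence, with $\bar s\in K^*$ the residue of $s$,
\begin{equation}\label{e:delta}
\varphi(\Delta)=\bar s^{\,\#R}\,\det(\psi_\fq(u_\fp))\prod_{\fq\in R}\epsilon_\fq .
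\end{equation}

We claim that $s_0s\Delta=0$ in $\T[1/p]$, and check this on each $\pi$-eigenspace.

Suppose $\pi$ is cuspidal and $s$ does not vanish at $\pi$. By (\ref{e:line}) the image of $L_\fq$ lies in a line, spanned by $(Y_\fq,X_\fq)$ say. Since $b\ne0$ at $\pi$, Lemma~\ref{l:cft}(a) shows that some $Y_\fq$ with $\fq\in R$ is non-zero. Write $r_{\fq\fp}=t_{\fq\fp}(Y_\fq,X_\fq)$ at $\pi$. Then (\ref{e:rel}) is a non-trivial relation among the rows of $(t_{\fq\fp})$. So $\Delta=\det(t_{\fq\fp})\prod X_\fq$ vanishes at $\pi$.

If $\pi$ is Eisenstein with $\Psi_1=d$, then $\eta_\fq=d$ on $G_\fq$, so all the $r''_{\fq\fp}$ vanish at $\pi$. If $\pi$ is Eisenstein with $\Psi_1=a$, then $s_0$ kills the eigenspace by Lemma~\ref{l:eis}.

This proves the claim. Since $\varphi(s_0s)$ is a unit, we get $\varphi(\Delta)=0$. Now (\ref{e:goal}) follows from (\ref{e:delta}).
\end{proof}

This completes the proofs of Theorem~\ref{t:V}, Theorem~\ref{t:main} and Corollary~\ref{c:minors}.

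\subsection{Brumer--Stark units}

\begin{proof}[Proof of Corollary~\ref{c:bs}]
Let $u$ be the Brumer--Stark unit for a depletion set $S'\not\ni\fp$ and a smoothing prime $\lambda$. Thus $\ord_\fp(\sigma u)=\zeta_{S',\lambda}(\sigma,0)$ for $\sigma\in\Gal(H'/F)$, and complex conjugation inverts $u$. By the main theorem of \cite{dhs}, the three formulas define the same elements $u_{\mathrm{an}}(\sigma)\in F_\fp^*$. By \cite[Proposition 6.3]{ds1}, these have valuation $\zeta_{S',\lambda}(\sigma,0)$, are compatible with norms, and are trivial for totally real extensions of $F\ne\Q$.

Continuous homomorphisms $\psi\colon F_\fp^*\to K$ separate the points of $F_\fp^*$ modulo roots of unity. So it suffices to show, for every character $\chi$ of $\Gal(H'/F)$, that the linear forms
\[
\psi\mapsto\sum_\sigma\chi(\sigma)\psi(u_{\mathrm{an}}(\sigma)),\qquad
\psi\mapsto\sum_\sigma\chi(\sigma)\psi(\sigma u)
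\]
agree. If $\chi$ is totally even, both vanish by the properties just listed.

Let $\chi$ be totally odd, and take $V=\{\fp\}$. The third formula of \cite{dhs} expresses the first form by cap products with the ray class cocycles of \cite[\S3.3]{ds}, over a subgroup of finite index in $\Gamma$. Corestriction to $\Gamma$, together with the sum over ray classes, replaces their congruence conditions by the factors $\chi_v^{-1}1_{\cO_v^*}$. So the first form is $\pm I_{w'}$, where $w'$ is defined like $w$ but has these factors exactly at the finite primes in $S'$. By Lemma~\ref{l:euler}, $I_{w'}$ is a multiple of $I_w$, since $\chi(v)\ne1$ for $v\in S-R$. By Theorem~\ref{t:V} it is therefore a multiple of $\psi\mapsto\psi(u_\fp)$.

The second form is also such a multiple, because $\sum_\sigma\sigma u\otimes\chi(\sigma)$ lies in the $\chi^{-1}$-eigenspace. The two forms agree at $o_\fp$, and $o_\fp(u_\fp)\ne0$. Hence they are equal.
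\end{proof}

\begin{thebibliography}{99}

\bibitem{bhyy} K. Bannai, K. Hagihara, K. Yamada, S. Yamamoto, \emph{Canonical equivariant cohomology classes generating zeta values of totally real fields}, arXiv:1911.02650.

\bibitem{bcg} N. Bergeron, P. Charollois, L. Garc\'ia, \emph{Cocycles de groupe pour $\mathrm{GL}_n$ et arrangements d'hyperplans}, CRM Monograph Series, Amer. Math. Soc., 2023.

\bibitem{chai} C.-L. Chai, \emph{Arithmetic minimal compactification of the Hilbert--Blumenthal moduli spaces}, Ann. of Math. 131 (1990).

\bibitem{cdg} P. Charollois, S. Dasgupta, M. Greenberg, \emph{Integral Eisenstein cocycles on $\mathrm{GL}_n$, II: Shintani's method}, Comment. Math. Helv. 90 (2015).

\bibitem{dpv} H. Darmon, A. Pozzi, J. Vonk, \emph{The values of the Dedekind--Rademacher cocycle at real multiplication points}, arXiv:2103.02490.

\bibitem{das} S. Dasgupta, \emph{Shintani zeta functions and Gross--Stark units for totally real fields}, Duke Math. J. 143 (2008).

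\bibitem{ddp} S. Dasgupta, H. Darmon, R. Pollack, \emph{Hilbert modular forms and the Gross--Stark conjecture}, Ann. of Math. 174 (2011).

\bibitem{dhs} S. Dasgupta, M. Honnor, M. Spie\ss, \emph{On the equality of three formulas for Brumer--Stark units}, arXiv:2211.01715.

\bibitem{dk} S. Dasgupta, M. Kakde, \emph{Brumer--Stark units and explicit class field theory}, arXiv:2103.02516.

\bibitem{dkv} S. Dasgupta, M. Kakde, K. Ventullo, \emph{On the Gross--Stark conjecture}, Ann. of Math. 188 (2018).

\bibitem{ds1} S. Dasgupta, M. Spie\ss, \emph{Partial zeta values, Gross's tower of fields conjecture, and Gross--Stark units}, J. Eur. Math. Soc. 20 (2018).

\bibitem{ds} S. Dasgupta, M. Spie\ss, \emph{On the characteristic polynomial of the Gross regulator matrix}, arXiv:1705.09432.

\bibitem{dia} F. Diamond, \emph{Compactifications of Iwahori-level Hilbert modular varieties}, arXiv:2211.06922.

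\bibitem{dim} M. Dimitrov, \emph{Compactifications arithm\'etiques des vari\'et\'es de Hilbert et formes modulaires de Hilbert pour $\Gamma_1(\fc,\fn)$}, in Geometric Aspects of Dwork Theory, de Gruyter, 2004.

\bibitem{gs} G. Gamarra Segovia, \emph{Eisenstein--Kronecker classes on Hilbert moduli spaces and a new construction of Katz's $p$-adic measure}, arXiv:2606.10626.

\bibitem{hida} H. Hida, \emph{Nearly ordinary Hecke algebras and Galois representations of several variables}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

\bibitem{hir} M. Hirose, \emph{Shintani zeta functions and a refinement of Gross's leading term conjecture}, arXiv:1602.00666.

\bibitem{h1} M. Honnor, \emph{Comparing two formulas for the Gross--Stark units}, arXiv:2108.06402.

\bibitem{h2} M. Honnor, \emph{On the root of unity ambiguity in a formula for the Brumer--Stark units}, arXiv:2302.12332.

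\bibitem{katz} N. Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. 49 (1978).

\bibitem{ks} G. Kings, J. Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, arXiv:1912.03657.

\bibitem{rap} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. 36 (1978).

\bibitem{ven} K. Ventullo, \emph{On the rank one abelian Gross--Stark conjecture}, Comment. Math. Helv. 90 (2015).

\bibitem{wiles} A. Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. 94 (1988).

\end{thebibliography}
\end{document}
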